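\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Rem}[Th]{Remark}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\N{\mathbb N}\def\P{\mathbb P}
\def\X{\mathcal X}\def\O{\mathcal O}\def\RR{\mathcal R}
\def\wt{\widetilde}\def\Hom{\mathrm{Hom}}

\begin{document}
\title{Deformations in the large of Hopf manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension $n\geq 2$, a compact complex manifold which is deformation equivalent to a Hopf manifold is a Hopf manifold. In particular, the global spherical shell of a primary Hopf manifold cannot be lost in a smooth limit. No metric assumption is made on the limit. For surfaces the result follows from Kodaira's topological characterization of Hopf surfaces, which fails in higher dimension.

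The theorem contains Siu's theorem on the global non-deformability of projective space, of which we obtain a new proof, and extends it to weighted projective spaces. We follow the eigenfunctions of the deck transformation to the universal cover of the limit. We then show, using a vector field of lowest weight, that they still form a polynomial ring.
\end{abstract}

\maketitle

MSC: 32G05, 32J18, 32M25

\tableofcontents

\section{Introduction: Can a global spherical shell disappear in the limit?}

\subsection{Closedness problems in complex geometry}

By a \emph{family} we mean a proper holomorphic submersion $p:\X\to B$ with connected fibers $X_b$ over a connected complex manifold. Deformation theory gives good control of the fibers close to a known one. Much less can be said about a fiber which is only a \emph{limit} of known ones. For instance, a limit of projective manifolds need not be K\"ahlerian \cite{Hi}. For this reason the question of Kodaira and Spencer \cite{KS}, whether a limit of projective spaces is a projective space, remained open for thirty years. It was answered by Siu \cite{Siu}, and the case of quadrics was settled by Hwang \cite{Hw}.

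The basic non-K\"ahlerian problem of this kind concerns \emph{global spherical shells} (GSS). These are holomorphically embedded neighborhoods of the sphere $S^{2n-1}\subset\C^n$ with connected complement. Dloussky and Teleman \cite{DT} studied degenerations of blown up Hopf surfaces, with the aim of showing that a limit of GSS surfaces contains a GSS. For surfaces this is now a consequence of the recent proof of the GSS conjecture \cite{OAI} (see also \cite{Li}). That proof constructs $b_2$ rational curves and applies \cite{DOT}, so it is confined to dimension two. In dimension $n\geq 3$ the problem was open, as far as we know, even for the simplest manifolds with a GSS, the primary Hopf manifolds. We solve it for them.

\subsection{Limits of Hopf manifolds}

Let $n\geq 2$. A \emph{contraction} is an automorphism $\gamma$ of $\C^n$ whose iterates converge to $0$ locally uniformly. The quotient $(\C^n\setminus\{0\})/\langle\gamma\rangle$ is a \emph{primary Hopf manifold}. A \emph{Hopf manifold} is a manifold which has a primary Hopf manifold as a finite unramified cover. By Haefliger's description of their versal deformations \cite{Ha}, \emph{in any family the set of primary Hopf fibers is open}. Our main result is that this set is also closed.

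\begin{Th}\label{main}
If one fiber of a family is a primary Hopf manifold, then all the fibers are primary Hopf manifolds. The same holds for arbitrary Hopf manifolds.
\end{Th}

For $n=2$ this follows from Kodaira's theorem that every complex structure on $S^1\times S^3$ is a Hopf structure \cite{Ko}. In higher dimension topology does not suffice. Brieskorn and Van de Ven \cite{BV} found other complex structures on products $S^1\times S^{2n-1}$, as quotients of punctured quasi-homogeneous singular hypersurfaces.

\begin{Cor}\label{exotic}
No Brieskorn--Van de Ven manifold is deformation equivalent to a Hopf manifold. In particular, $S^1\times S^5$ carries complex structures which are homotopic as almost complex structures but are not deformation equivalent.
\end{Cor}

For relatively prime positive integers $w_1,\dots,w_n$, let $\P(w)$ be the weighted projective space, with its orbifold structure as the quotient $(\C^n\setminus\{0\})/\C^*$. A family of orbifolds is defined as above, the projection being a submersion in the orbifold charts.

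\begin{Th}\label{weighted}
If one fiber of a family of compact complex orbifolds is isomorphic to $\P(w)$, then all the fibers are.
\end{Th}

The case $w=(1,\dots,1)$ is Siu's theorem, which we do not use.

The difficulty is that the coordinates which identify the universal cover $\wt X_t$ with $\C^n\setminus\{0\}$ may diverge as $t\to 0$. The ring of polynomials does have a limit $\bar R\subset\O(\wt X_0)$. But a priori $\bar R$ is not finitely generated, and its elements of positive degree may have common zeros. Moreover, the smoothness of the limit is essential. The punctured hypersurfaces $xy-z^2=tv$ in $\C^4$, divided by a homothety of weights $(1,1,1,2)$, are Hopf threefolds for $t\neq0$, and their limit ring is not a polynomial ring.

In section \ref{spectrum} we construct $\bar R$. As in \cite{DT}, the starting point is the Gauduchon degree of the flat line bundles. In section \ref{fields} we extend an Euler vector field $\theta$ to the limit, and we prove that it generates a proper $\C^*$-action. In section \ref{lowest} we consider the limit $\xi$ of a constant vector field of lowest weight. A degree computation along one general orbit of $\xi$ produces a point where $\xi$ is a non-zero multiple of $\theta$, and the structure of $\bar R$ can be read off at this point.

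Limits of holomorphic vector fields are already used in \cite{Siu} and \cite{Hw}. The principle that a vector field of negative weight detects projective space is due, for projective varieties, to Mori--Sumihiro \cite{MS} and Wahl \cite{Wa}.

We do not settle the closedness problem for \emph{blown up} Hopf manifolds of dimension $n\geq3$; see Remark \ref{open}.

\section{The eigenfunctions of the deck transformation}\label{spectrum}

Let $\gamma$ be a contraction, and let $a_1,\dots,a_n$ be the eigenvalues of $d\gamma(0)$, suitably ordered. By the Poincar\'e--Dulac theorem there are global coordinates $x_1,\dots,x_n$ on $\C^n$ in which $\gamma^*x_i-a_ix_i$ is a linear combination of monomials $x^m$ in $x_1,\dots,x_{i-1}$ with $a^m=a_i$. Holomorphic functions on $\C^n\setminus\{0\}$ extend to $\C^n$. Expanding them in Taylor series, we obtain:

\begin{Rem}\label{PD}
The generalized $\lambda$-eigenspace of $\gamma^*$ in $\O(\C^n\setminus\{0\})$ is spanned by the monomials $x^m$ with $a^m=\lambda$.
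\end{Rem}

In sections \ref{spectrum}--\ref{lowest}, $p:\X\to\Delta$ is a family over a disk, and $0$ lies in the closure of the open set of primary Hopf fibers. Our goal is to prove that $X_0$ is a primary Hopf manifold. We are free to shrink $\Delta$ and to make base changes $t\mapsto t^k$.

All the fibers have fundamental group $\Z$. Let $\wt\X$ be the universal cover of $\X$, with fibers $\wt X_t$. Let $f$ be a generator of the deck group, and let $h$ be a smooth real function on $\wt\X$ with $h\circ f=h+1$. It is proper on each $\wt X_t$.

Call a subset of $\Delta$ \emph{thick} if it meets every neighborhood of $0$ in an uncountable set. A thick set remains thick when a countable set is removed. If it is covered by finitely many sets, one of them is thick. Replacing $f$ by $f^{-1}$ if necessary, we find a thick set $A\subset\Delta\setminus\{0\}$ such that, for $t\in A$, we have $\wt X_t\simeq\C^n\setminus\{0\}$ with $f$ acting as a contraction. We will replace $A$ by thick subsets several times. Note that a holomorphic identity which holds over $A$ holds on all of $\wt\X$.

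For $\lambda\in\C^*$ put $\kappa(\lambda)=-\log|\lambda|$. Let $L_\lambda$ be the flat line bundle whose sections are the functions $g$ on the universal cover with $f^*g=\lambda g$. Fix a smooth family of Gauduchon metrics $\omega_t$, and normalize $dd^c$ by $dd^c\log|g|=[\mathrm{div}\,g]$. Then
\begin{equation}\label{degree}
\deg_{\omega_t}L_\lambda=c(t)\,\kappa(\lambda),\qquad c(t):=-\int_{X_t}dd^ch\wedge\omega_t^{n-1}.
\end{equation}

\begin{Lem}\label{positive}
One has $c(0)>0$.
\end{Lem}

\begin{proof}
For $t\in A$ the function $\psi_t=\log|x_1|/\kappa(a_1)$ is plurisubharmonic on $\wt X_t$, and $\psi_t\circ f=\psi_t-1$. Thus $\psi_t+h$ descends to $X_t$, and $dd^c(\psi_t+h)\geq-C\omega_t$ uniformly for small $t$. Add a constant to $\psi_t$ so that $\sup(\psi_t+h)=0$. We apply the compactness theorem for plurisubharmonic functions in product charts along the connected fiber $X_0$. It gives a plurisubharmonic limit $\psi\not\equiv-\infty$ on $\wt X_0$ with $\psi\circ f=\psi-1$.

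The positive current $dd^c\psi$ on $X_0$ has mass $c(0)$. If $c(0)=0$, then $\psi$ is pluriharmonic, and $\partial\psi$ is a non-zero closed holomorphic 1-form on $X_0$. By the maximum principle its real and imaginary parts are independent in $H^1(X_0,\R)$. This contradicts $b_1(X_0)=1$.
\end{proof}

\begin{Prop}\label{eigen}
After a base change, and after shrinking $\Delta$ and $A$, there are holomorphic functions $a_1,\dots,a_n$ on $\Delta$ with $0<|a_i|<1$, whose values at any $t\in A$ are the eigenvalues of the contraction defining $X_t$.
\end{Prop}

\begin{proof}
For $t\in A$ we have $K_{X_t}^{-1}\simeq L_\delta$, where $\delta$ is the product of the eigenvalues. The degree of $K_{X_t}$ is continuous in $t$. By (\ref{degree}) and Lemma \ref{positive}, there is $\varepsilon>0$ such that $|\delta|>\varepsilon$ for all small $t\in A$. Hence all the eigenvalues lie in the annulus $\{\varepsilon<|\lambda|<1\}$.

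By the semicontinuity theorem, the set
$$\Sigma=\{(t,\lambda)\in\Delta\times\C^*\mid H^0(X_t,L_\lambda)\neq0\}$$
is analytic. By the maximum principle it contains no point with $|\lambda|=1$ and $\lambda\neq1$. Therefore its fibers over $\Delta$ are discrete. Moreover, by the open mapping theorem, $\Sigma$ coincides with $\Delta\times\{1\}$ near $\{0\}\times S^1$.

Decrease $\varepsilon$ so that the fiber of $\Sigma$ over $0$ misses the circle $|\lambda|=\varepsilon$. Then $\Sigma\cap\{\varepsilon<|\lambda|<1\}$ is finite over a small disk. After a base change, its one-dimensional part is a finite union of graphs of holomorphic functions. For $t\in A$ each eigenvalue lies on one of these graphs. One choice of $n$ graphs, with possible repetitions, occurs for a thick set of values of $t$.
\end{proof}

Put $\alpha_i=a_i(0)$, and let $\Lambda\subset\C^*$ be the group generated by the $\alpha_i$. For $\mu\in\Lambda$ the set $M_\mu=\{m\in\N^n\mid\alpha^m=\mu\}$ is finite. Let $\RR_\mu$ be the sheaf on $\Delta$ whose sections over an open set are the holomorphic functions on its preimage in $\wt\X$ which are annihilated by the operator
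$$F_\mu=\prod_{m\in M_\mu}\big(f^*-a(t)^m\big).$$
This sheaf is stable under $f^*$. Let $R_\mu$ be its stalk at $0$, and let $K$ be the fraction field of $\C\{t\}$. Put
$$R=\bigoplus_{\mu\in\Lambda}R_\mu,\qquad \bar R=R/tR=\bigoplus_{\mu\in\Lambda}\bar R_\mu.$$

\begin{Prop}\label{algebra}
After shrinking $\Delta$ and $A$, the following hold.
\begin{enumerate}
\item $\RR_\mu$ is free of rank $|M_\mu|$, and $\RR_\mu\RR_\nu\subset\RR_{\mu\nu}$.
\item There are $z_i\in\RR_{\alpha_i}(\Delta)$ such that $R\otimes K$ is the polynomial ring $K[z_1,\dots,z_n]$. For $t\in A$ the map $z:\wt X_t\to\C^n\setminus\{0\}$ is biholomorphic.
\item For every $t\neq0$ the map $z:\wt X_t\to\C^n$ is locally biholomorphic.
\item Restriction embeds $\bar R$ in $\O(\wt X_0)$, and $f^*-\mu$ is nilpotent on $\bar R_\mu$.
\end{enumerate}
\end{Prop}

\begin{proof}
The companion matrix of $F_\mu$ defines a holomorphic vector bundle on $\X$ whose direct image is $\RR_\mu$. So $\RR_\mu$ is coherent and torsion-free, hence free on the disk. Outside a discrete set, its fiber at $t$ is the kernel of $F_\mu$ in $\O(\wt X_t)$.

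Remove from $A$ all these discrete sets. Remove also the zeros of all the functions $a^m-a^{m'}$ which do not vanish identically. By Remark \ref{PD} and the Cayley--Hamilton theorem, the fiber of $\RR_\mu$ at $t\in A$ has the basis $(x^m)_{m\in M_\mu}$. This gives the rank. The inclusion $\RR_\mu\RR_\nu\subset\RR_{\mu\nu}$ holds over $A$, hence everywhere.

Choose $z_i\in\RR_{\alpha_i}(\Delta)$ restricting to $x_i$ on one fiber over $A$. The monomials $(z^m)_{m\in M_\mu}$ form a basis of $\RR_\mu$ outside a discrete set, which we also remove from $A$. For $t\in A$ the $z_i$ then generate $\C[x_1,\dots,x_n]$ and vanish at the origin. This proves (2).

The relative form $dz_1\wedge\dots\wedge dz_n$ is multiplied by $a_1\cdots a_n$ under $f^*$. Its zero divisor therefore descends to $\X$. This divisor misses the fibers over $A$, so its image in $\Delta$ is discrete. This gives (3).

Finally, if $g\in R_\mu$ vanishes on $\wt X_0$, then $g/t\in R_\mu$. On $\wt X_0$ the operator $F_\mu$ is a power of $f^*-\mu$, and distinct generalized eigenspaces are independent. This gives (4).
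\end{proof}

\section{Extension theorems for vector fields}\label{fields}

The functions $z_i$ may become dependent on $\wt X_0$. We first show that this cannot happen for the whole algebra. The proof combines Siegel's counting argument \cite{Sie} with an argument on logarithmic differentials in the spirit of Ax \cite{Ax}.

\begin{Th}\label{rank}
The algebra $\bar R$ contains $n$ functions whose differentials are independent at the general point of $\wt X_0$.
\end{Th}

\begin{proof}
The maps $\mu^{-1}f^*$ on the spaces $\bar R_\mu$ define a locally unipotent automorphism of $\bar R$. Its logarithm $N$ is a locally nilpotent derivation. The kernel of $N$ in $\bar R_\mu$ consists of the eigenfunctions of $f^*$. We choose three kinds of functions.
\begin{itemize}
\item Consider the quotients of two eigenfunctions in $\bar R$ with the same eigenvalue. Let $k_1,\dots,k_r$ be a maximal family of such quotients with generically independent differentials.
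\item Let $s$ be the rank of $\Lambda$. Let $g_1,\dots,g_s\in\bar R$ be non-zero eigenfunctions with multiplicatively independent eigenvalues.
\item If $N\neq0$, put $\epsilon=1$ and $u=g/Ng$, where $g$ is homogeneous with $Ng\neq0$ and $N^2g=0$. Then $Nu=1$ and $f^*u=u+1$. If $N=0$, put $\epsilon=0$ and omit $u$ in what follows.
\end{itemize}
We will show that these $r+s+\epsilon$ elements of the fraction field of $\bar R$ have independent differentials, and that $r+s+\epsilon\geq n$. This implies the theorem.

Let $\rho:X'\to V$ be an algebraic reduction of $X_0$ \cite{Ue}. Thus $X'$ is a smooth modification of $X_0$, $V$ is a projective manifold, $\rho$ is surjective with connected fibers, and every meromorphic function on $X'$ comes from $V$. We have $\pi_1(X')=\Z$, and we pull all our functions back to the universal cover of $X'$. Let $\Phi$ be a general fiber of $\rho$, and let $\wt\Phi$ be a connected component of its preimage.

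\medskip
\noindent{\it Claim 1: The stabilizer of $\wt\Phi$ is generated by $f^d$ for some $d\geq1$. No holomorphic function $v$ on $\wt\Phi$ satisfies $v\circ f^d=v+b$ with a constant $b\neq0$.}
\medskip

Suppose that $\pi_1(\Phi)\to\pi_1(X')$ is trivial, and let $V^\circ$ be the set of regular values of $\rho$. The surjection $\pi_1(\rho^{-1}(V^\circ))\to\Z$ then factors through $\pi_1(V^\circ)$. A small loop around a divisor in $V\setminus V^\circ$ has a non-zero power which lifts, up to homotopy, to the boundary of a disk in $X'$. So the surjection factors through $\pi_1(V)$. Since $\pi_1(V)$ is a quotient of $\pi_1(X')$, we get $b_1(V)=1$. This is impossible for a projective manifold.

For the second statement, $\mathrm{Im}(v/b)$ would descend to a pluriharmonic function on the compact manifold $\Phi$. Then $v$ would be constant, which contradicts $b\neq0$.

\medskip
\noindent{\it Claim 2: The forms $dk_j$, $dg_i/g_i$, $du$ are generically independent.}
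\medskip

These are meromorphic forms on $X'$. If they were dependent, Cramer's rule would give a non-trivial relation whose coefficients are meromorphic on $X'$. The $dk_j$ are independent, so the restriction of this relation to $\wt\Phi$ reads
$$\sum_i c_i\frac{dg_i}{g_i}+c\,du=0,$$
with constants $c_i,c$ which are not all zero. By Claim 1, $u$ is not constant on $\wt\Phi$, so $(c_i)\neq0$.

Consider loops in $\wt\Phi$ which avoid the zeros and poles of our functions. The period vectors of $(dg_i/g_i)_i$ along these loops lie in $(2\pi i\Z)^s$ and are annihilated by $(c_i)$. Hence they are annihilated by some non-zero $m\in\Z^s$. It follows that $\prod g_i^{m_i}$ has neither zeros nor poles on $\wt\Phi$, and has a holomorphic logarithm $v$. The eigenvalue of this product is not a root of unity, so $v\circ f^d-v$ is a non-zero constant. This contradicts Claim 1.

\medskip
\noindent{\it Claim 3: There is a constant $C$ such that $\dim\bar R_\mu\leq C(1+\kappa(\mu))^{r+\epsilon}$ whenever $M_\mu\neq\emptyset$.}
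\medskip

The multiplicity of a divisor at a point is bounded by a constant times its volume. By the analogue of (\ref{degree}) on $X'$, a non-zero section of $L_\mu$ therefore vanishes to order at most $C_0\kappa(\mu)$ at every point, with $C_0$ independent of $\mu$.

Let $W=\ker N\cap\bar R_\mu$, and let $0\neq v_0\in W$. Choose a point at which $v_0\neq0$ and at which the $k_j$ are holomorphic with independent differentials. By the maximality of the family $(k_j)$, every quotient $v/v_0$ with $v\in W$ is a function of $k_1,\dots,k_r$ near this point. It is determined by its Taylor coefficients of order at most $C_0\kappa(\mu)$. So $\dim W\leq C(1+\kappa(\mu))^r$.

It remains to bound the Jordan blocks of $N$ when $N\neq0$. The polar divisor of $u$ descends to $X'$, and by Claim 1 it meets $\Phi$. So it has a component $D$ with $\rho(D)=V$. Every non-zero meromorphic function on $X'$ has order zero along $D$.

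Let $v\in\bar R_\mu$ satisfy $N^jv\neq0$ and $N^{j+1}v=0$. Since $Nu=1$, we can write $v=\sum_{i\leq j}e_iu^i$, where the $e_i$ are meromorphic sections of $L_\mu$ and $e_j=N^jv/j!$ is holomorphic. The non-zero $e_i$ all have the same order along $D$. Hence, along the preimage of $D$,
$$0\leq\mathrm{ord}(v)=\mathrm{ord}(e_ju^j)\leq C_0\kappa(\mu)-j.$$
This proves Claim 3.

\medskip
The number of $\mu$ with $M_\mu\neq\emptyset$ and $\kappa(\mu)\leq k$ is $O(k^s)$. On the other hand,
$$\sum_{\kappa(\mu)\leq k}\dim\bar R_\mu=\Big|\Big\{m\in\N^n\ \Big|\ \sum m_i\kappa(\alpha_i)\leq k\Big\}\Big|$$
grows like $k^n$. Claim 3 now gives $n\leq r+s+\epsilon$.
\end{proof}

By Proposition \ref{algebra}, the vertical vector fields $\partial_i=\partial/\partial z_i$ are holomorphic for $t\neq0$ and meromorphic along $\wt X_0$. A $K$-derivation $\eta$ of $K[z]$ thus defines a meromorphic vector field $\sum\eta(z_i)\partial_i$ over a small disk.

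\begin{Cor}[extension theorem]\label{extension}
If $\eta(R)\subset R$, then $\eta$ is holomorphic along $\wt X_0$.
\end{Cor}

\begin{proof}
Suppose that $\eta$ has a pole of order $k>0$. Then $t^k\eta$ restricts to a non-zero vector field on $\wt X_0$ which annihilates $\bar R$. This contradicts Theorem \ref{rank}.
\end{proof}

For $\chi\in\Hom(\Lambda,\R)$, the derivation $\theta_\chi=\sum\chi(\alpha_i)z_i\partial_i$ acts on $R_\mu$ as multiplication by $\chi(\mu)$. So it is a holomorphic vector field on $\wt\X$. It commutes with $f^*$, so it descends to $\X$ and is complete. The maps $\exp(i\theta_\chi)$ define an action on $\wt\X$ of the compact torus
$$T=\Hom(\Lambda,\R)/\Hom(\Lambda,2\pi\Z),$$
because they do so over $A$.

The homomorphism $\kappa$ is positive on all the $\alpha_i$. By rational approximation we find a homomorphism $\deg:\Lambda\to\Z$ with $w_i:=\deg\alpha_i>0$ for all $i$. It defines a grading of $R$ and $\bar R$ by non-negative integers, and the only elements of degree zero in $\bar R$ are the constants. We renumber so that $w:=w_n$ is the largest weight. The Euler field
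$$\theta:=\theta_{\deg}=\sum_i w_iz_i\partial_i$$
generates a holomorphic $\C^*$-action on $\wt\X$.

\begin{Lem}\label{fixed}
\begin{enumerate}
\item If $\chi(\alpha_i)>0$ for all $i$, then $\theta_\chi$ has no zero on $\wt X_0$.
\item A finite subgroup of $\C^*$ which fixes a point of $\wt X_0$ has order at most $w$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $T'\subset T$ be a closed subgroup which fixes a point of $\wt X_0$. Its action is linearizable at this point and preserves the coordinate $t$. So its fixed set is a submanifold on which $t$ is a submersion. Hence $T'$ fixes a point of $\wt X_t=\C^n\setminus\{0\}$ for some $t\in A$, and therefore leaves one of the $z_i$ invariant. We obtain (1) by applying this to the closure of $\{\exp(is\theta_\chi)\mid s\in\R\}$. In case (2) we see that the order of the group divides some $w_i$.
\end{proof}

If the functions of positive degree have common zeros on $\wt X_0$, they give no direct information about the orbits contained in their zero set. We control these orbits by means of Lyapunov exponents. The grading of the jets used below is familiar from the theory of non-stationary normal forms (compare \cite{GK}).

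\begin{Th}\label{proper}
The $\C^*$-action on $\wt X_0$ is proper, with compact quotient.
\end{Th}

\begin{proof}
Put $\varphi=\exp\theta$. Let $\sigma$ be an ergodic $\varphi$-invariant probability measure on $X_0$, and put $\ell=\int(h\circ\varphi-h)\,d\sigma$.

\medskip
\noindent{\it Claim: $\ell<0$.}
\medskip

The automorphism $\varphi$ acts on the bundle $J^k$ of $k$-jets of holomorphic functions on $X_0$. By the theorem of Oseledets \cite{Os}, for $\sigma$-almost every $y$ and for all $k$ we have $J^k_y=\bigoplus_{\lambda\in\R}E_\lambda$. Here $E_\lambda$ is the space of jets $v$ such that
$$\|\varphi^j_*v\|\leq e^{\lambda j+o(|j|)}\quad\text{as } j\to\pm\infty.$$
Choose such a point $y$ and a lift $\wt y$. By Birkhoff's theorem we may also assume that the integers $n_j=\lfloor h(\varphi^j\wt y)\rfloor$ satisfy $n_j/j\to\ell$ as $j\to\pm\infty$.

The product of jets is bounded and $\varphi$-equivariant, so $E_\lambda E_{\lambda'}\subset E_{\lambda+\lambda'}$. Multiplication by $\lambda$ on $E_\lambda$ is therefore a derivation of the algebra $J^k_y$. It preserves the maximal ideal, which is the fiber of an invariant subbundle. These derivations are compatible as $k$ varies. They define a formal vector field $\eta$ at $\wt y$ which vanishes at $\wt y$.

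Let $g\in\bar R_\mu$. The image under $\varphi_*^j$ of the jet of $g$ at $\wt y$ is represented by the jet of
$$g\circ\varphi^{-j}\circ f^{n_j}=e^{-j\deg\mu}\,(f^*)^{n_j}g$$
at a point of the compact set $\{0\leq h\leq1\}$. The only eigenvalue of $f^*$ on the finite-dimensional space $\bar R_\mu$ is $\mu$. So this jet has norm at most $e^{-j\chi(\mu)+o(|j|)}$, where $\chi=\deg+\ell\kappa$.

Thus $\eta g=-\chi(\mu)g$, and $\eta+\theta_\chi$ annihilates $\bar R$. By Theorem \ref{rank} we get $\theta_\chi=-\eta$, so $\theta_\chi(\wt y)=0$. Lemma \ref{fixed} (1) excludes this if $\ell\geq0$. The claim is proved.

\medskip
The integral of the continuous function $h\circ\varphi-h$ is therefore negative for every invariant probability measure on $X_0$. By weak compactness, its Birkhoff averages are eventually bounded above by a negative constant, uniformly on $X_0$. Hence there are $c,C>0$ such that
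$$h(\lambda\cdot x)\leq h(x)-c\log|\lambda|+C\qquad\text{for all } x\in\wt X_0,\ |\lambda|\geq1.$$
This shows that the action is proper, and that every orbit meets the compact set $\{h=0\}$.
\end{proof}

\section{The vector field of lowest weight. Proof of the main theorem}\label{lowest}

Let $q$ be the integer for which $\xi:=t^q\partial_n$ is holomorphic along $\wt X_0$ and does not vanish identically on $\wt X_0$. We have $q\geq0$, because $\xi z_n=t^q$. For $g\in R_\mu$ the function $\xi g$ is holomorphic and belongs to $R_{\mu/\alpha_n}\otimes K$, so it belongs to $R_{\mu/\alpha_n}$. Thus $\xi$ is a derivation of $R$ which lowers the degree by $w$. It is locally nilpotent, and $[\theta,\xi]=-w\xi$. By Theorem \ref{rank} it acts non-trivially on $\bar R$.

\begin{Prop}\label{radial}
The vector field $\zeta:=\theta-w\xi$ has a zero on $\wt X_0$.
\end{Prop}

\begin{proof}
Choose a homogeneous element $g\in\bar R$ such that $b:=\xi g\neq0$ and $\xi b=0$. Then $\xi(g/b)=1$, so $\bar R\subset(\ker\xi)[b^{-1},g]$. By Theorem \ref{rank}, $\ker\xi$ contains homogeneous elements $b_1,\dots,b_{n-1}$ with generically independent differentials. Replacing them by powers, we may assume that they have the same degree $k>0$.

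Fix a point $x_0\in\wt X_0$ at which $b$ and $b_1$ do not vanish and the $db_i$ are independent. Let $S$ be the normalization of the irreducible component through $x_0$ of the closed analytic set
$$\{b_1(x_0)\,b_i=b_i(x_0)\,b_1\ \text{ for } 2\leq i\leq n-1\}\subset\wt X_0.$$
This component is a surface. It is invariant under $\C^*$ and under the local flow of $\xi$, and both lift to $S$. The fields $\theta$ and $\xi$ are independent at $x_0$, because there $\xi g\neq0$, $\xi b_1=0$ and $\theta b_1\neq0$.

By Theorem \ref{proper}, $\C^*$ acts properly on $S$ with compact quotient. The isotropy groups are finite, of order at most $w$, by Lemma \ref{fixed}. The singular set of $S$ is discrete and invariant, hence empty. We now pass to the quotient of $\C^*$ which acts effectively on $S$. This divides $w$, $k$ and all the isotropy orders by the same integer, and we keep the same notation.

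By the slice theorem \cite{Ho}, $S$ is a Seifert $\C^*$-bundle over a compact Riemann surface $\Gamma$. Over a neighborhood of a point $Q\in\Gamma$, it is the quotient of $\{|x|<1\}\times\C^*$ by a free action of a cyclic group whose order is the isotropy order $m_Q$. In the coordinates $(x,y)$ of this chart,
$$\theta=y\partial_y,\qquad \xi=y^{-w}\big(\phi(x)\partial_x+\psi(x)\,y\partial_y\big),\qquad b_1=\beta(x)y^k.$$
Functions of degree $j$ are the sections of the $j$-th power of an orbifold line bundle $L$ on $\Gamma$. Let $d$ be the degree of $L$. The expressions $y^{-w}\phi\,\partial_x$ define a non-zero holomorphic section of $T_\Gamma^{\rm orb}\otimes L^{-w}$. Let $e_Q$ be the vanishing order of $\phi$ at $x=0$ in the chart at $Q$. Counting the zeros of this section, we get
$$\sum_Q\frac{e_Q}{m_Q}=2-2\,\mathrm{genus}(\Gamma)-\sum_Q\Big(1-\frac1{m_Q}\Big)-wd,$$
that is,
\begin{equation}\label{count}
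wd=2-2\,\mathrm{genus}(\Gamma)-\sum_Q\Big(1+\frac{e_Q-1}{m_Q}\Big).
\end{equation}

The function $b_1$ has a zero on $S$. Otherwise $g^k/b_1^{\deg g}$ would be holomorphic on $\Gamma$, hence constant, and $\xi g$ would vanish on $S$. In particular $d>0$. Let $P\in\Gamma$ be a point over which $b_1$ vanishes, and let $r\geq1$ be the order of $\beta$ at this point. The equation $\xi b_1=0$ reads $\phi\beta'+k\psi\beta=0$. It gives
\begin{equation}\label{residue}
\phi(0)=0,\qquad k\psi(0)=-r\phi'(0).
\end{equation}

So $e_P\geq1$, and the term of $P$ in the sum (\ref{count}) is at least $1$. The term of any other point $Q$ is at least $1$ if $e_Q\geq1$, and equals $1-1/m_Q$ if $e_Q=0$. Since $wd>0$, we conclude that the genus is zero, that $e_Q=0$ for all $Q\neq P$, and that at most one point $Q\neq P$ has $m_Q>1$. Let $m'$ be the isotropy order of this point, with $m'=1$ if there is none. Then
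$$wd=\frac1{m'}-\frac{e_P-1}{m_P}.$$
There are no other orbifold points, so $d\,m_Pm'$ is a positive integer. Hence
$$w\leq w\,d\,m_Pm'=m_P-(e_P-1)m'.$$
But $m_P\leq w$. Therefore $e_P=1$.

Now (\ref{residue}) gives $\psi(0)\neq0$. Along the orbit over $P$ we have $\xi=\psi(0)y^{-w}\theta$, and the coefficient takes every non-zero value. So $\zeta$ vanishes at some point of the image of this orbit in $\wt X_0$.
\end{proof}

\begin{Prop}\label{polynomial}
The algebra $\bar R$ is a polynomial ring in $n$ variables.
\end{Prop}

\begin{proof}
Let $o\in\wt X_0$ be a zero of $\zeta$. The automorphism $E=\exp(-\xi)$ of $R$ maps $z_n$ to $z_n-t^q$ and fixes the other $z_i$. Put $z_i'=Ez_i$. Then
$$\zeta=\sum_i w_iz_i'\partial_i,\qquad \zeta\circ E=E\circ\theta.$$
So $\zeta$ is diagonalizable on $\bar R$. Its eigenspace for the eigenvalue $k$ has dimension
$$\pi(k):=\Big|\Big\{m\in\N^n\ \Big|\ \sum m_iw_i=k\Big\}\Big|.$$

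Consider the Jordan decomposition of $\zeta$ on the finite-dimensional algebras $\O_{\wt\X,o}/\mathfrak m_o^j$. The nilpotent parts are compatible derivations, so they define a formal vector field. This field annihilates the eigenfunctions $t,z_1',\dots,z_n'$. Their Jacobian is not identically zero, so the field is zero. Hence there are formal coordinates $t,v_1,\dots,v_n$ at $o$ in which
$$\zeta=\sum_i\lambda_iv_i\frac{\partial}{\partial v_i}.$$
It follows that the complex subspace $\{\zeta=0\}$ is smooth at $o$, and that $t$ is a submersion on it. So it contains a local section $o(t)$ through $o$. For $t\in A$, the linear part of $\zeta|_{\wt X_t}$ at $o(t)$ has the eigenvalues $w_1,\dots,w_n$. By continuity, $\lambda_i=w_i$ after a permutation.

Therefore the $k$-eigenspace of $\zeta$ in $\widehat\O_{\wt X_0,o}=\C[[v_1,\dots,v_n]]$ also has dimension $\pi(k)$. Since $\wt X_0$ is connected, Taylor expansion at $o$ is injective on $\bar R$. Comparing dimensions, we see that it maps $\bar R$ isomorphically onto $\C[v_1,\dots,v_n]$.
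\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first show that $X_0$ is a primary Hopf manifold. The ideal $\mathfrak m=\bigoplus_{\mu\neq1}\bar R_\mu$ is maximal, so $\dim\mathfrak m/\mathfrak m^2=n$ by Proposition \ref{polynomial}. Choose $\Lambda$-homogeneous elements $y_1,\dots,y_n\in R$ which induce a basis of this space. By induction on the degree, their images generate $\bar R$. These images are then algebraically independent. By Nakayama's lemma the monomials in the $y_i$ give bases of all the modules $R_\mu$. Thus $R=\C\{t\}[y_1,\dots,y_n]$.

By Corollary \ref{extension} the derivations $\partial/\partial y_i$ are holomorphic vector fields along $\wt X_0$. Hence the map $y=(y_1,\dots,y_n):\wt X_0\to\C^n$ is locally biholomorphic. It is equivariant for a linear $\C^*$-action on $\C^n$ with positive weights. Since $\theta$ has no zero, $y$ omits the origin.

The group $\C^*$ acts cocompactly on $\wt X_0$ and properly on $\C^n\setminus\{0\}$. So $y:\wt X_0\to\C^n\setminus\{0\}$ is proper. It is therefore a covering of a simply connected manifold, hence biholomorphic. It conjugates $f$ to a polynomial automorphism. Each $y_i$ lies in a finite-dimensional $f^*$-invariant space whose only eigenvalue has modulus less than $1$, so this automorphism is a contraction. Thus $X_0$ is a primary Hopf manifold.

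We have shown that, in a family over a disk, the open set of primary Hopf fibers is closed. Any two points of $B$ are joined by a chain of holomorphic disks, and the first statement follows. For the second, we may again assume that the base is a disk. A finite unramified cover of one fiber then extends to the family, and we apply the first statement to this cover.
\end{proof}

\section{Weighted projective spaces. Other complex structures on $S^1\times S^{2n-1}$}

\begin{proof}[Proof of Theorem \ref{weighted}]
We may assume that the family is $\mathcal Y\to\Delta$, with $Y_{t_0}=\P(w)$. Ehresmann's argument applies to orbifolds, so the family is differentiably trivial. Hence $\O(-1)$ extends to a differentiable orbifold line bundle $H$ on $\mathcal Y$. Put $W=\sum w_i$. The isomorphism $\O(-W)\simeq K_{\P(w)}$ extends to a differentiable isomorphism $H^W\simeq K_{\mathcal Y/\Delta}$. Taking $W$-th roots of local holomorphic frames of $K_{\mathcal Y/\Delta}$, we obtain a holomorphic structure on $H$ which extends that of $\O(-1)$.

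The complement $H^\times$ of the zero section is $\C^*$-equivariantly diffeomorphic to $(\C^n\setminus\{0\})\times\Delta$. In particular it is a manifold. Its quotient by the homothety $1/2$ is a family with a primary Hopf fiber. By Theorem \ref{main}, every $H_t^\times$ is biholomorphic to $\C^n\setminus\{0\}$, and this homothety or its inverse is a contraction.

Laurent expansion along the $\C^*$-orbits shows that the generalized eigenfunctions of the homothety are homogeneous. So the $\C^*$-action is diagonal in Poincar\'e--Dulac coordinates, with non-zero weights of the same sign. Thus $Y_t$ is a weighted projective space. For each $k$, the number of weights divisible by $k$ is the dimension of the fixed set in $H_t^\times$ of the $k$-th roots of unity, or zero if this set is empty. These numbers do not depend on $t$, and they determine the weights.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exotic}]
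The universal cover of a Brieskorn--Van de Ven manifold is $V\setminus\{0\}$, where $V$ is a normal affine hypersurface which is singular at $0$. By Hartogs' theorem, a biholomorphism $V\setminus\{0\}\simeq\C^n\setminus\{0\}$ would extend to $V\simeq\C^n$. So the manifold is not a Hopf manifold, and Theorem \ref{main} applies.

For $V=\{x_0^3+x_1^2+x_2^2+x_3^2=0\}$ the quotient is diffeomorphic to $S^1\times S^5$ \cite{BV}. The space $SO(6)/U(3)=\P^3$ has trivial $\pi_1$, $\pi_5$ and $\pi_6$. So all almost complex structures on $S^1\times S^5$ which induce a given orientation are homotopic.
\end{proof}

We end by returning to the situation of \cite{DT}.

\begin{Rem}\label{open}\rm
Suppose that, for $t\neq0$, the fiber $X_t$ is a primary Hopf manifold blown up at finitely many distinct points, with exceptional divisor $E_t$. Let $\delta(t)$ be the product of the eigenvalues of the contraction. Lemma \ref{positive} holds with the same proof, and (\ref{degree}) gives
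$$(n-1)\deg_{\omega_t}\O(E_t)=c(t)\,\kappa(\delta(t))+\deg_{\omega_t}K_{X_t}.$$
So, in every dimension, the volume of $E_t$ explodes exactly when $\delta(t)\to0$. In that case Proposition \ref{eigen} fails. Even without explosion, the Euler field has poles along $E_t$, and the proof of Theorem \ref{proper} does not apply. For $n\geq3$ we do not know whether the limit of such a family always contains a global spherical shell.
\end{Rem}

\end{document}
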